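\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\G}{\Gamma}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{A II$_1$ factor determined by its operator space up to complete isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

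\begin{document}

\begin{abstract}
We construct a Connes embeddable II$_1$ factor $M$ with separable predual such that every factor completely isomorphic to $M$ is $*$-isomorphic to $M$. No weak* continuity is assumed. The space $M$ is not completely isomorphic to its square, nor to the complexification of any real operator space. The main new tool is a stability theorem for completely bounded approximate representations of a group of elementary matrices.
\end{abstract}

\maketitle

\section{Introduction}

The complexification $X_c$ of a real operator space \cite{Ru} is completely isometric to its complex conjugate. The conjugate of a $C^*$-algebra is its opposite algebra. So Connes' factors that are not isomorphic to their opposites \cite{Co1} are not complexifications. This is the obstruction that Blecher and Kalantar meet when they ask which spaces arise from their $G$-ification \cite[Section 7]{BK}.

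That obstruction is isometric: it works because a complete isometry remembers the product. Complete isomorphisms forget a great deal. All infinite dimensional injective factors with separable predual are completely isomorphic to $B(\ell^2)$ \cite{CS}, and the free group factors are completely isomorphic to their squares \cite{Ar}. Injectivity itself is preserved, by work of Christensen--Sinclair, Pisier and Haagerup (see \cite[Section 1]{Pi}). Finer invariants are known for preduals and $L^p$-spaces (see e.g.\ \cite{HRS,HM,HS}), but an isomorphism between the algebras need not come from their preduals. The classification of noninjective algebras was raised as a problem already in \cite{CS}. We consider the following form of it: \emph{can the complete isomorphism class of a factor tell it apart from its opposite, or even determine it?}

Both are possible. Below, $M^t$ is the amplification of $M$ by $t$.

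\begin{thmintro}\label{main}
There is a Connes embeddable {\rm II}$_1$ factor $M$ with separable predual such that the following hold for every $t>0$.
\begin{itemize}
\item[(1)] Every factor completely isomorphic to $M^t$ is $*$-isomorphic to $M^t$. Every factor completely isomorphic to $M^t$ as a real operator space is $*$-isomorphic to $M^t$ or to its opposite.
\item[(2)] $M^t$ is not completely isomorphic to its opposite, and hence not to the complexification of any real operator space.
\item[(3)] $M^t$ is not completely isomorphic to $M^t\oplus M^t$, nor to $M^s$ for $s\ne t$.
\end{itemize}
\end{thmintro}

We know of no II$_1$ factor in the literature that has been shown to have any one of these three properties. We obtain all of them from a trace on the Banach algebra $CB(M)$.

The difficulty lies with singular maps. These produce homomorphisms into ultraproducts only, and $M$, $M^{\op}$ and $M^t$ all embed in each other's ultrapowers. However, the homomorphisms that arise have completely bounded lifts, and the next theorem turns such homomorphisms into true ones. Its precise form is Theorem~\ref{stab}.

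\begin{thmintro}\label{introstab}
There is a countably infinite hyperlinear icc group $\G$ with the following property. Let $u_i:\G\to N_i$ be an asymptotic representation in arbitrary tracial von Neumann algebras, which is uniformly bounded in the Herz--Schur multiplier norm. Then the $u_i$ are asymptotically compressions of unitary representations of $\G$ on Hilbert $N_i$-modules of dimension $1+o(1)$.
\end{thmintro}

The paper is arranged as follows. Section~\ref{S2} proves Theorem~\ref{introstab}. The idea of moving an average to infinity in summably small steps is due to Lafforgue \cite{La}. It was applied to Schur multipliers in \cite{LS,HKL}, and Oppenheim \cite{Op} carried it out inside discrete groups using Heisenberg subgroups. Our new step is to do this for averages over \emph{triangles}, which test multiplicativity.

In Section~\ref{S3} we extract homomorphisms from completely bounded maps between II$_1$ factors, first from normal maps and then from singular ones.

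In Section~\ref{S4} we build $M$ as a free product of two copies of $L(\G)$, amalgamated over a hyperfinite subfactor in general position. This construction, and the resulting rigidity for embeddings, are due to Fern\'andez Quero, Ioana and Tan \cite{FIT}, building on \cite{IPP,Po3}; see \cite{PV} for earlier factors with only trivial self-embeddings. We need a variant of their conclusion, so we include a proof.

Section~\ref{S5} contains the trace on $CB(M)$ and the proof of Theorem~\ref{main}. Section~\ref{S6} gives some examples.

We use \cite{BLM} for operator spaces, and \cite{AP,Ta} for von Neumann algebras and their bimodules.

\section{The stability theorem}\label{S2}

\subsection{Multipliers and means}\label{prelim}

Let $G$ be a discrete group. Let $N$ be a von Neumann algebra with a faithful normal finite trace $\tau$, acting on $L^2(N)$. We write $\Tr$ for the induced unnormalized trace on matrices over $N$ of any size.

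A scalar kernel is a \emph{Schur multiplier} of norm at most $C$ if it has the form $\langle\eta_y,\xi_x\rangle$ with $\sup\|\xi_x\|\sup\|\eta_y\|\le C$. This condition passes to pointwise limits.

\begin{defn}
A function $u:G\to N$ is a \emph{multiplier} of norm at most $C$ if $u(gh)=A(g)B(h)$, where the $B(h)$ are operators from $L^2(N)$ to some Hilbert space, the $A(g)$ are operators back, and $\sup\|A(g)\|\sup\|B(h)\|\le C$.

A function $f:G\to L^1(N)$ is \emph{factorable} if $f(gh)=\xi(g)\eta(h)$ for rows $\xi(g)$ and columns $\eta(h)$ over $L^2(N)$ that are uniformly bounded in $\|\cdot\|_2$. Equivalently, $\tau(f(gh)^*y)=\langle\pi(y)\eta_h,\xi_g\rangle$ for a normal representation $\pi$ of $N$ and bounded families of vectors.
\end{defn}

A completely bounded map has the form $V^*\pi(\cdot)W$, so its restriction to a group of unitaries is a multiplier. If $u$ is a multiplier and $f$ is factorable, then
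\begin{equation}\label{pair}
\tau\big(f(gh)^*u(gh)\big)=\sum_j\big\langle B(h)\eta_j(h)^*,\,A(g)^*\xi_j(g)\big\rangle .
\end{equation}
So $g\mapsto\tau(f(g)^*u(g))$ is a scalar multiplier, of norm at most the product of the bounds for $A,B,\xi,\eta$.

By Grothendieck's double limit criterion, a function $\vf$ on $G$ is weakly almost periodic (WAP) whenever the kernel $\vf(gh)$ is a uniform limit of Schur multipliers. By the Ryll-Nardzewski theorem the WAP functions have a unique invariant mean $\m$. It is invariant on both sides, and the constant $\m(\vf)$ is a uniform limit of convex combinations of right translates of $\vf$. We extend $\m$ to a state on $\ell^\infty(G)$, and write $\m_g$ for the resulting weak* integral of a bounded function with values in a dual space.

A \emph{finite representation} of $G$ over $N$ is a homomorphism $\pi$ into the unitary group of $p(N\bar\otimes B(\ell^2(I)))p$, where $\Tr p<\infty$. Its \emph{coefficients} are the functions $a\pi(g)b$, with $a$ a bounded row and $b$ a bounded column. They are both multipliers and factorable.

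A positive definite function $\Phi:G\to N$ can be written $\Phi(g)=\zeta^*\lambda(g)\zeta$, with $\zeta$ a bounded column and $\lambda$ a unitary representation in a corner of some $N\bar\otimes B(\ell^2(I))$. Put
\begin{equation}\label{gns}
b_\Phi=\m_g\,\lambda(g)\zeta\zeta^*\lambda(g)^*,\qquad\text{so that}\qquad \|b_\Phi\|_2^2=\m_g\|\Phi(g)\|_2^2 .
\end{equation}
The operator $b_\Phi$ is bounded and positive. It is the orthogonal projection of $\zeta\zeta^*$ onto the elements of $L^2(\Tr)$ commuting with $\lambda(G)$.

\subsection{The group}

Let $\cR=\big(\bigotimes_{\bZ}M_2(\bF_2)\big)\rtimes\bZ$ be the algebraic crossed product by the shift $s$. Its center is $\bF_2$. Let $D_n$ be the product of the tensor factors in positions $-n,\dots,n$. It contains a unital subfield $F_n$ of order $q_n=2^{2^{2n+1}}$. Let $V_n$ be the span of the sets $D_ns^jD_n$ for $j=-1,0,1$. Write $V_n^k$ for the span of the products of $k$ elements of $V_n$. Then $V_0$ generates $\cR$, the space $V_n$ is an $F_n$-bimodule, and
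\begin{equation}\label{growth}
1\in V_n\subset V_{n+1}\subset V_n^9,\qquad \dim V_n\le 3\cdot4^{2n+2}.
\end{equation}
The last inclusion holds because $D_{n+1}$ is spanned by $(sD_ns^{-1})D_n(s^{-1}D_ns)\subset V_n^4$.

Let $\G=EL_6(\cR)$ be the group generated by the elementary matrices $e_{ij}(r)$, with $r\in\cR$ and $i\ne j$ in $\bZ_6$.

\begin{lem}
$L(\G)$ is a Connes embeddable {\rm II}$_1$ factor.
\end{lem}

\begin{proof}
A finite subset of $\cR$ embeds in the finite ring $(\bigotimes_{\bZ_k}M_2(\bF_2))\rtimes\bZ_k$ for large $k$, with its partial sum and product preserved. So $\G$ embeds locally in finite groups, and is hyperlinear.

Suppose $g$ has a finite conjugacy class. Then $g$ commutes with all $e_{ij}(r)$ for $r$ in an additive subgroup $J$ of finite index. For large $n$ there is a nonzero $r_0\in J\cap F_n$. Since $r_0$ is invertible, $g$ is diagonal, and each $g_{jj}$ commutes with $r_0^{-1}J$. So the commutant $C$ of $g_{jj}$ has finite index in $\cR$. The finite group $\cR/C$ is a vector space over the fields $C\cap F_n$, whose orders are unbounded. Hence $C=\cR$ and $g=1$.
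\end{proof}

\subsection{Averages over triangles}

\begin{defn}
A \emph{triangle function} is a function $k:\G^3\to\bC$ with $k(gx,gy,gz)=k(x,y,z)$ for all $g$, which is a Schur multiplier of norm at most $1$ in any two variables when the third is fixed. For a finitely supported measure $\nu$ on $\G^3$, let $\|\nu\|_\triangle$ be the supremum of $|\int k\,d\nu|$ over such $k$.
\end{defn}

This seminorm is invariant under right translation by $\G^3$ and under permutation of the variables. If $\tau$ is a state and $u_1,u_2,u_3$ are multipliers of norm at most $1$, then
\begin{equation}\label{tri}
k(x,y,z)=\tau\big(u_1(x^{-1}y)\,u_2(y^{-1}z)\,u_3(z^{-1}x)\big)
\end{equation}
is a triangle function. Indeed it equals $\langle B_1(y)u_2(y^{-1}z),A_1(x^{-1})^*u_3(z^{-1}x)^*\rangle$, and $\tau$ is cyclic.

We write $[\alpha,\beta,\gamma]$ for the product of three finitely supported probability measures, and we identify a finite set with its uniform measure. A \emph{Heisenberg subgroup} over $\bF_q$ is a homomorphic image $H=XYZ\subset\G$ of the unitriangular $3\times3$ matrices over $\bF_q$. Here $Z$ is the image of the center, and $X,Y$ are the images of the other two root groups, in either order.

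\begin{lem}\label{move}
Suppose that $\alpha,\beta,\gamma$ are left invariant under $X,Y,H$ respectively. Then $\|[c\alpha,\beta,\gamma]-[\alpha,\beta,\gamma]\|_\triangle\le2q^{-1/2}$ for every $c\in Z$.
\end{lem}

\begin{proof}
By the invariance of $\gamma$ and $k$, the integral of $k(cx,y,z)$ against $[\alpha,\beta,\gamma]$ is the average over $h\in H$ of the integrals of $k(hcx,hy,z)$. Fix $z$ and write $k(x,y,z)=\langle\eta_y,\xi_x\rangle$. Put $\xi(h)=\int\xi_{hx}\,d\alpha(x)$ and $\eta(h)=\int\eta_{hy}\,d\beta(y)$. These lie in the unit ball of a vector valued $L^2(H)$. Under the right regular representation $\rho$ they are fixed by $X$ and by $Y$ respectively. The average in question is $\langle\eta,\rho(c)\xi\rangle$.

Decompose $\rho$ according to the characters of the center. The trivial character contributes a term independent of $c$. Let $p_X,p_Y$ be the averaging projections. For a nontrivial character, the commutation relation gives $p_X\rho(y)p_X=0$ for $1\neq y\in Y$. So $p_Xp_Yp_X=q^{-1}p_X$ there, and these characters together contribute at most $q^{-1/2}$.
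\end{proof}

Fix $n$. For $i\ne j$ put $E_{ij}=e_{ij}(V_n^l)$, where $l\equiv j-i \pmod 6$ and $1\le l\le5$. For $c\in\bZ_6$, order the indices as $c+1<c+2<\dots<c+6$. Let $K_c=K_c^{(n)}$ be the finite unitriangular group formed by the product of the $E_{ij}$ with $i<j$ in this order. Subgroups of this kind appear in \cite{EJ,KO}. Define
\[
\nu_n=[K_0,K_2,K_4].
\]

\begin{prop}\label{chain}
We have $\sum_n\|\nu_{n+1}-\nu_n\|_\triangle<\infty$. Also $\|\nu_n\gamma-\nu_n\|_\triangle\to0$ for each $\gamma\in\G^3$.
\end{prop}

\begin{proof}
Put $q=q_n$ and $d=\dim V_n^5$. Call $e_{ij}(a_1\cdots a_l)\in E_{ij}$, with all $a_r\in V_n$, a monomial. Each element of $E_{ij}$ is a product of at most $d$ monomials. Suppose $j$ lies strictly inside the arc $i,i+1,\dots,k$. Then each monomial $e_{ik}(ab)$ of $E_{ik}$ is central in a Heisenberg subgroup over $F_n$ with root groups
\[
e_{ij}(aF_n)\subset E_{ij},\qquad e_{jk}(F_nb)\subset E_{jk},\qquad e_{ik}(aF_nb)\subset E_{ik}.
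\]

Let $A$ be the product of the $E_{ij}$ with $2\le i<j\le6$. Then $K_0=R_0\rtimes A$ and $K_1=R_1\rtimes A$, where $R_0=\prod_kE_{1k}$ and $R_1=\prod_kE_{k1}$. We claim that
\begin{equation}\label{slide}
\|[zA,K_2,K_4]-[A,K_2,K_4]\|_\triangle\le16\,d\,q^{-1/2},\qquad z\in R_0\cup R_1 .
\end{equation}

Write $z_2,\dots,z_6$ for the off-diagonal entries of the row or column $z$. A group $E_{ij}\subset A$ commutes with $z\in R_0$ if $z_i=0$, and with $z\in R_1$ if $z_j=0$. In these cases $zA$ is left $E_{ij}$-invariant. The orders defining $K_2$ and $K_4$ are $3,4,5,6,1,2$ and $5,6,1,2,3,4$. So Lemma~\ref{move} lets us multiply $zA$ on the left by a monomial, at a cost of $2q^{-1/2}$, in each of the following cases.
\[
\begin{array}{c|c|c|c|c|c}
 &\text{hypothesis}&\text{monomial in}&X\text{ in}&Y\text{ in}&H\text{ in}\\ \hline
\text{(a)}&z\in R_0,\ z_2=0&E_{1k},\ k=3,4&E_{2k}&E_{12}\subset K_2&K_4\\
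\text{(b)}&z\in R_0,\ z_4=0&E_{3k},\ k=5,6&E_{4k}&E_{34}\subset K_4&K_2\\
\text{(c)}&z\in R_1,\ z_6=0&E_{k1},\ k=3,4&E_{k6}&E_{61}\subset K_4&K_2\\
\text{(d)}&z\in R_1,\ z_3=0&E_{24}&E_{23}&E_{34}\subset K_2&K_4
\end{array}
\]
Left multiplication by an element of $K_2\cap K_4$ costs nothing, and this group contains $E_{12}$, $E_{51}$ and $E_{61}$. In (b) and (d) the monomial $c$ lies in $A$, so $czA=(czc^{-1})A$. Thus (b) with $c=e_{3k}(r)$ adds $z_3r$ to $z_k$, and (d) with $c=e_{24}(r)$ adds $rz_4$ to $z_2$.

To reach a given $z\in R_0$, start from the identity. Set $z_3=a_1a_2$ by (a), apply (b), and reset $z_3$ to $0$ by (a). These three moves add an arbitrary product $a_1\cdots a_{k-1}$ to $z_k$, for $k=5$ or $6$. Fill in $z_5$ and $z_6$ in this way, then $z_3$ and $z_4$ by (a), and finally $z_2$. For $z\in R_1$, first fill in $z_2$ by (c) and (d), with $z_4$ as the temporary entry. Then fill in $z_3$ and $z_4$ by (c), and finally $z_5$ and $z_6$. At most $8d$ moves are used, which proves \eqref{slide}.

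Averaging \eqref{slide} over $R_0$ and over $R_1$ gives $\|\nu_n-[K_1,K_2,K_4]\|_\triangle\le32dq^{-1/2}$. So right translation of the first variable by an element of $K_0\cup K_1$ moves $\nu_n$ by at most $\delta_n=64dq^{-1/2}$. The set $K_0\cup K_1$ contains $S_n=\bigcup_je_{j,j+1}(V_n)$. By the symmetry $i\mapsto i+2$, right translation of any one variable by an element of $S_n$ moves $\nu_n$ by at most $\delta_n$. Since $S_0\subset S_n$ generates $\G$, the second assertion follows.

An element of $K_c^{(n+1)}$ is a product of $15$ elementary matrices with entries in $V_n^{45}$. Each such entry is a sum of at most $(\dim V_n)^{45}$ products $a_1\cdots a_{45}$. By the relation $[e_{ij}(a),e_{jk}(b)]=e_{ik}(ab)$, each $e_{ij}(a_1\cdots a_{45})$ is a word in $S_n$ of length bounded independently of $n$. So by \eqref{growth} the elements of $K_c^{(n+1)}$ have $S_n$-length at most $C^{n+1}$, for an absolute constant $C$.

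Since $K_c^{(n)}\subset K_c^{(n+1)}$, the measure $\nu_{n+1}$ is the average of $\nu_n\gamma$ over $\gamma\in K_0^{(n+1)}\times K_2^{(n+1)}\times K_4^{(n+1)}$. Hence $\|\nu_{n+1}-\nu_n\|_\triangle\le3C^{n+1}\delta_n$. This is summable because $q_n$ grows doubly exponentially.
\end{proof}

Put $\ep_n=\sum_{j\ge n}\|\nu_{j+1}-\nu_j\|_\triangle$, and let $\mu_n$ be the law of $x^{-1}y$ under $\nu_n$. A first consequence is property (T$^*$) of \cite{HKL}.

\begin{cor}\label{Tstar}
If $\vf$ is a scalar multiplier on $\G$ of norm at most $C$, then $|\m(\vf)-\int\vf\,d\mu_n|\le C\ep_n$. So $\m$ is continuous for pointwise convergence on bounded sets of scalar multipliers.
\end{cor}

\begin{proof}
Apply Proposition~\ref{chain} to $C^{-1}\vf(x^{-1}y)$. The functional $\lim_n\int\vf\,d\mu_n$ is unital, right invariant and contractive for the supremum norm. Therefore it equals $\m$.
\end{proof}

In particular $\G$ has property (T), as is known from \cite{EJ}.

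\subsection{Stability}

Let $N_i$ be von Neumann algebras with faithful normal tracial states. A uniformly bounded sequence of maps $u_i:G\to N_i$ is an \emph{asymptotic representation} if $\|u_i(1)-1\|_2\to0$ and $\|u_i(g)^*u_i(h)-u_i(g^{-1}h)\|_2\to0$ for all $g,h$. Equivalently, it defines a unitary representation in each tracial ultraproduct of the $N_i$.

\begin{thm}\label{stab}
Let $u_i:\G\to N_i$ be an asymptotic representation consisting of multipliers of norm at most $C$. Then there are finite representations $\pi_i$ of $\G$ over $N_i$, and uniformly bounded columns $\zeta_i$, such that
\[
\Tr\pi_i(1)\to1\qquad\text{and}\qquad\|\zeta_i^*\pi_i(g)\zeta_i-u_i(g)\|_2\to0\quad(g\in\G).
\]
\end{thm}

\begin{proof}
We replace $u_i$ first by a function that factors inside $N_i$, and then by a positive definite function. Put
\[
\psi_{i,n}(g)=\int u_i(gx^{-1}y)\,u_i(y^{-1}z)\,u_i(z^{-1}x)\,d\nu_n .
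\]
For a contraction $a\in N_i$, the function $a\,u_i(g\,\cdot)$ is a multiplier of norm at most $C$. So by \eqref{tri} and Proposition~\ref{chain} there is $\psi_i(g)\in N_i$, of norm at most $C^3$, with $\|\psi_{i,n}(g)-\psi_i(g)\|_1\le C^3\ep_n$. This bound does not depend on $i$. For fixed $n$ we have $\|\psi_{i,n}(g)-u_i(g)\|_2\to0$, since $\nu_n$ has finite support. Hence $\|\psi_i(g)-u_i(g)\|_2\to0$.

By Proposition~\ref{chain} again, we may replace $x$ by $xh$ in the limit. This gives
\[
\psi_i(gh)=\lim_n\int\big(u_i(gx^{-1}y)\,u_i(y^{-1}z)\big)\,u_i(z^{-1}xh)\,d\nu_n=\lim_n\alpha_n(g)\beta_n(h)
\]
in $\|\cdot\|_2$. Here $\alpha_n(g)$ is a finite row over $N_i$ of norm at most $C^2$, and $\beta_n(h)$ is a finite column of norm at most $C$. For $a\in N_i$ and $k=k_1k_2$ it follows that
\[
\tau\big(a\,\psi_i(kg)^*\psi_i(kh)\big)=\lim_n\Tr\big(\alpha_n(k_1)^*\alpha_n(k_1)\cdot\beta_n(k_2h)\,a\,\beta_n(k_2g)^*\big).
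\]
So the left side is a scalar multiplier in $k$ of norm at most $C^6\|a\|$.

Put $\Phi_i(g)=\m_k\,\psi_i(k)^*\psi_i(kg)$. By invariance, $\Phi_i(g^{-1}h)=\m_k\,\psi_i(kg)^*\psi_i(kh)$, so $\Phi_i$ is positive definite. By Corollary~\ref{Tstar}, $\Phi_i(g)$ is within $C^6\ep_n$ in $L^1$ of $\int\psi_i(k)^*\psi_i(kg)\,d\mu_n(k)$. As before, we conclude that $\|\Phi_i(g)-u_i(g)\|_2\to0$.

The rest is a standard use of property (T), as in \cite{Ki}. Write $\Phi_i=\zeta_i^*\lambda_i(\cdot)\zeta_i$ and $b_i=b_{\Phi_i}$. The positive definite functions $\|\Phi_i(g)\|_2^2$ tend pointwise to $1$. So $\|b_i\|_2\to1$ by \eqref{gns} and Corollary~\ref{Tstar}, and therefore $\|b_i-\zeta_i\zeta_i^*\|_2\to0$. Since $\|\zeta_i^*\zeta_i-1\|_2\to0$, we get $\|b_i^2-b_i\|_2\to0$. Thus $p_i=1_{[1/2,\infty)}(b_i)$ satisfies $\|p_i-\zeta_i\zeta_i^*\|_2\to0$. Hence $\Tr p_i\to1$ and $\|(1-p_i)\zeta_i\|_2\to0$. Take $\pi_i=p_i\lambda_i$.
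\end{proof}

\section{From completely bounded maps to homomorphisms}\label{S3}

In this section $M$ is any II$_1$ factor, and its unitary group $U(M)$ is regarded as a discrete group.

Let $v=V^*\pi(\cdot)W$ be a completely bounded map on a von Neumann algebra. Splitting $\pi$ into its normal and singular parts gives the decomposition $v=v_n+v_s$ into a normal and a singular completely bounded map. If $v$ takes values in $M\subset B(L^2(M))$, then
\begin{equation}\label{vfact}
\tau\big((gh)^*v(y)\big)=\langle\pi(y)Wh^*,Vg\rangle\quad(g,h\in U(M)),\qquad\|v(y)\|_2^2\le\omega(yy^*).
\end{equation}
Here $\omega$ is a positive functional, and $\pi$ and $\omega$ can be taken normal, or singular, when $v$ is. A singular positive functional on a II$_1$ factor is carried by projections of arbitrarily small trace \cite[Theorem III.3.8]{Ta}.

\subsection{The elementary part of a map}

For $T\in CB(M)$ define
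\[
\tr(T)=\m_{g\in U(M)}\,\tau(g^*T(g)).
\]
The integrand is WAP by \eqref{pair}. Let $L_{a,b}(x)=axb$. Invariance of $\m$ gives, first for unitary $a,b$ and then by linearity,
\begin{equation}\label{trace}
\tr(L_{a,b}T)=\tr(TL_{a,b}),\qquad\tr(L_{a,b})=\tau(a)\tau(b).
\end{equation}

Let $M\otimes_{eh}M\subset CB(M)$ be the algebra of maps $S=\sum_jL_{a_j,b_j}$ with $\sum a_ja_j^*$ and $\sum b_j^*b_j$ bounded. By \eqref{vfact}, for a normal $v\in CB(M)$ we have
\begin{equation}\label{sum}
\tr(vS)=\sum_j\tr(vL_{a_j,b_j}).
\end{equation}

\begin{lem}\label{elem}
For each $T\in CB(M)$ there is a unique $T^\circ\in M\otimes_{eh}M$ with $\tr(L_{a,b}T^\circ)=\tr(L_{a,b}T)$ for all $a,b\in M$. Moreover $\|T^\circ\|_{cb}\le\|T\|_{cb}$.
\end{lem}

\begin{proof}
The numbers $\sum_j\tau(aa_j)\tau(b_jb)$ determine the normal map $\sum a_j(\cdot)b_j$ on the rank one operators of $L^2(M)$. This gives uniqueness.

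For existence, write $x\otimes\bar y$ for the rank one operator $\langle\cdot,y\rangle x$. Define
\[
\langle\hat T(x\otimes\bar y)y',x'\rangle=\tr(L_{x'^*,y'}\,T\,L_{x,y^*}),\qquad x,y,x',y'\in M .
\]
Let $x_1,\dots,x_d\in M$ be orthonormal, and let $\ep>0$. By Dixmier's averaging theorem there are unitaries $w_1,\dots,w_n$ such that $r=n^{-1/2}[x_kw_\alpha]_{\alpha,k}\in M_{n,d}(M)$ satisfies $\|r^*r-1\|<\ep$. Consider the map on $M_d$ given by
\[
z\mapsto\m_g\,(\mathrm{id}\otimes\tau)\big((1\otimes g^*)\,r^*\,T_n(r(z\otimes g)r^*)\,r\big).
\]
Its cb norm is at most $(1+\ep)^2\|T\|_{cb}$. By \eqref{trace} the $w_\alpha$ cancel, and this map is the compression of $\hat T$ to the span of the $x_k$.

So $\hat T$ extends to a map $K(L^2(M))\to B(L^2(M))$ of cb norm at most $\|T\|_{cb}$. It is an $M'$-bimodule map, again by \eqref{trace}. By Haagerup's theorem \cite[Theorem 3.1]{Sm}, such a map has the form $\sum a_j(\cdot)b_j$ with $a_j,b_j\in M$ and $\|\sum a_ja_j^*\|\,\|\sum b_j^*b_j\|\le\|\hat T\|_{cb}^2$. Take $T^\circ=\sum L_{a_j,b_j}$.
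\end{proof}

\subsection{Normal maps}

Let $G$ and $N$ be as in Section~\ref{prelim}. We say that $w:G\to N$ \emph{correlates} with a finite representation $\pi$ if $\m_g\,\tau(s(g)^*w(g))\ne0$ for some coefficient $s$ of $\pi$.

\begin{lem}\label{conv}
Let $w:G\to N$ be bounded, and either a multiplier or factorable. Let $f$ be factorable and bounded in $L^2(N)$. Put $\psi(g)=(w\star f)(g)=\m_k\,w(k)^*f(kg)$.
\begin{itemize}
\item[(1)] The function $k\mapsto\tau(w(kg)^*f(kh)y)$ is WAP for all $g,h\in G$ and $y\in N$. Hence $\psi(g^{-1}h)=\m_k\,w(kg)^*f(kh)$. Also $\psi$ is factorable.
\end{itemize}
Suppose in addition that $\psi$ is bounded in $N$.
\begin{itemize}
\item[(2)] If $\tau(\psi(1))\ne0$ then $\m_g\|\psi(g)\|_2^2>0$.
\item[(3)] If $\psi$ correlates with $\pi$ then so does $w$.
\end{itemize}
\end{lem}

\begin{proof}
Write $f(gh)=\xi(g)\eta(h)$.

(1) After replacing $w$ and $f$ by $w(\cdot\,g)$ and $f(\cdot\,h)y$, we need only treat $\vf=\tau(w^*f)$. If $w$ is a multiplier, use \eqref{pair}. Otherwise let $w(gh)=\alpha(g)\beta(h)$ be a factorization into rows and columns. Let $p_g$ and $q_h$ be the spectral projections of $\alpha(g)\alpha(g)^*$ and $\beta(h)^*\beta(h)$ for $[0,r]$. Then $p_g\alpha(g)$ and $\beta(h)q_h$ are uniformly bounded operators. So $\tau((p_gw(gh)q_h)^*f(gh))$ is a Schur multiplier, by the computation \eqref{pair}. By Chebyshev's inequality it differs from $\vf(gh)$ by $O(r^{-1/2})$, uniformly. Thus $\vf$ is WAP. Finally, $\psi(gh)=(\m_k\,w(k)^*\xi(kg))\,\eta(h)$.

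(2) For finitely supported probability measures $\mu,\nu$ on $G$, form the matrices
\[
W=[\sqrt{\mu(k)\nu(g)}\,w(kg)]_{k,g},\qquad F=[\sqrt{\mu(k)\nu(g)}\,f(kg)]_{k,g}.
\]
There is $C$, independent of $\mu$ and $\nu$, with $\|W\|_2\le C$ and $\|F\|_1\le C$. The second bound holds because $f$ is factorable. Splitting $F$ by the spectral projection $1_{(\delta,\infty)}(|F|)$ gives
\[
|\Tr(W^*F)|\le(C/\delta)^{1/2}\|W^*F\|_2+C(C\delta)^{1/2}.
\]
Fix $\nu$. By (1) and Mazur's theorem, $\mu$ can be chosen so that $W^*F$ is arbitrarily close in $L^2$ to $[\sqrt{\nu(g)\nu(h)}\,\psi(g^{-1}h)]_{g,h}$. This matrix has trace $\tau(\psi(1))$. Taking $\delta$ small, we find $c>0$ with $\iint\|\psi(g^{-1}h)\|_2^2\,d\nu\,d\nu\ge c$ for all $\nu$. By (1) applied to the pair $(\psi,\psi)$, the function $\|\psi(\cdot)\|_2^2$ is WAP. So its mean is at least $c$.

(3) Let $s(g)=a\pi(g)b$. Then
\[
\tau\big(s(g)^*w(k)^*f(kg)\big)=\Tr\big(a^*w(k)^*\xi(k)\cdot\eta(g)b^*\pi(g)^*\big).
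\]
This is the inner product of a bounded function of $k$ with a bounded function of $g$, so $\m_k$ and $\m_g$ commute on it. By \eqref{pair} and left invariance, $\m_g\,f(kg)b^*\pi(g)^*=c\,\pi(k)$ for a fixed $L^2$ row $c$. Thus
\[
\m_g\,\tau(s(g)^*\psi(g))=\m_k\,\tau(w(k)^*c\,\pi(k)a^*).
\]
Now approximate $c$ by bounded rows.
\end{proof}

\begin{prop}\label{normal}
Let $u:M\to N$ be completely bounded. Suppose that $\m_g\,\tau(f(g)^*u(g))\ne0$ for some factorable $f:U(M)\to L^1(N)$. Then $u$ correlates with a nonzero normal $*$-homomorphism $\theta:M\to M_k(N)$. Moreover, for some $C$, $\theta$ is a pointwise $\|\cdot\|_2$-limit of convex combinations of maps
\begin{equation}\label{hull}
x\mapsto a\,u(gxh)\,b,\qquad g,h\in U(M),\quad a,b^*\in M_{k,1}(N),\quad\|a\|\|b\|\le C.
\end{equation}
The hypothesis holds whenever $\tr(vu)\ne0$ for a normal completely bounded $v:N\to M$.
\end{prop}

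\begin{proof}
The last assertion follows from \eqref{vfact}.

We have $f(g)=\xi(1)\eta(g)$. Multiplying on the left by a large spectral projection of $\xi(1)\xi(1)^*$ changes $f$ by a uniformly small amount in $L^1$. So we may assume that $f$ is bounded in $L^2$. Put $\psi=u\star f$, so that $\tau(\psi(1))\ne0$.

Since $\psi(g)=\m_k\,u(kg^{-1})^*f(k)$, we have $\|\psi(g)y\|_2^2\le\|u\|^2\,\m_k\|f(k)y\|_2^2$ for $y\in N$. So the normal functionals with densities $\psi(g)^*\psi(g)$ are all dominated by one positive functional, and hence by its normal part. Let $\rho$ be the density of that normal part. Multiply $f$ on the right by a large spectral projection of $\rho$. Then $\psi$ becomes bounded in $N$, and still $\tau(\psi(1))\ne0$.

By Lemma~\ref{conv}(1), $\Phi=\psi\star\psi$ is positive definite. Applying (2) to $\psi$ gives $\tau(\Phi(1))>0$, and applying it to $\Phi$ then gives $b_\Phi\ne0$. Take a nonzero projection $p=1_{[\delta,\infty)}(b_\Phi)$ with $\delta>0$. It has finite trace. After cutting by a central projection of $N$, it is equivalent to a projection in some $M_k(N)$. In the notation of \eqref{gns}, the representation $\pi=p\lambda$ satisfies
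\[
\m_g\,\tau\big((\zeta^*\pi(g)\zeta)^*\Phi(g)\big)=\Tr(p\,b_\Phi^2)>0 .
\]
Two applications of (3) show that $u$ correlates with $\pi$.

Regard $\pi$ as taking values in $M_k(N)$, and choose a column $a$ and a row $b$ with $\m_g\Tr(\pi(g)^*a\,u(g)\,b)\ne0$. Put
\[
\bar u(x)=\m_g\m_h\,\pi(g)^*a\,u(gxh)\,b\,\pi(h)^*,\qquad x\in M.
\]
By \eqref{pair} and invariance, $\bar u(gxh)=\pi(g)\bar u(x)\pi(h)$. So $c=\bar u(1)$ commutes with $\pi(U(M))$. For $c'$ in this commutant we have
\[
\Tr(c'c)=\m_g\Tr(\pi(g)^*c'a\,u(g)\,b).
\]
In particular $c\ne0$. By polar decomposition, the commutant contains a nonzero projection $e\le\pi(1)$ and an element $c'=ec'$ with $c'c=e$.

The linear map $\theta=c'\bar u$ equals $e\pi$ on $U(M)$, so it is a $*$-homomorphism. It is normal by uniqueness of the trace on $M$. The last display shows that $u$ correlates with $\theta$. The approximation by maps \eqref{hull} follows from the definition of $\bar u$ and Mazur's theorem.
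\end{proof}

\subsection{Singular maps}

In this subsection $N$ is also a II$_1$ factor. We assume that $u:M\to N$ and $v:N\to M$ are completely bounded, that $v$ is singular, and that $\tr(vu)\ne0$. The slicing of a density in the next proof is in the spirit of \cite{Co2}.

\begin{lem}\label{slice}
For each countable subgroup $G\subset U(M)$ there are numbers $t_i\to0$, and maps $u_i:M\to N^{t_i}$ with $\sup\|u_i\|_{cb}<\infty$, which restrict to an asymptotic representation of $G$.
\end{lem}

\begin{proof}
Assume that $\|u\|_{cb},\|v\|_{cb}<1$. Put $\vf(g)=\tau(g^*vu(g))$, and fix an integer $l\ge8$ with $33/l<|\m(\vf)|$. Let $E\subset U(M)$ be a finite set containing $1$, and let $\delta>0$.

\emph{Step 1: a normal model on $E$.} Put $\phi_g(y)=\tau(g^*v(y))$. By \eqref{vfact}, $\phi_{gh}=\langle\pi(\cdot)\eta_h,\xi_g\rangle$, where $\pi$ is singular and the vectors have norm less than $1$. Choose a projection $e\in N$ with $\tau(e)<\delta$ such that $\pi(e)$ fixes $\xi_g$ and $\eta_g$ for $g\in E$.

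Let $Y$ be the space of $E\times E$ matrices of normal functionals on $eNe$. Norm it by the infimum of $\max\|\xi_g\|\max\|\eta_h\|$ over expressions of the above form with a normal representation. Every positive functional on $M_{2|E|}(eNe)$ is a weak* limit of normal positive functionals. So $[\phi_{gh}]$ has norm less than $1$ in $Y^{**}$. It lies in the bidual of the subspace of matrices whose $(g,h)$ entry depends only on $gh$. Goldstine's theorem for this subspace gives $f:EE\to L^1(eNe)$ such that, for $g,h\in E$,
\[
f(gh)=\xi(g)\eta(h),\qquad\|\xi(g)\|_2,\|\eta(h)\|_2\le1,\qquad|\tau(f(g)^*u(g))-\vf(g)|<\delta .
\]

\emph{Step 2: slicing.} For $j\in\bZ$, let $e_j$ be the spectral projection of $\xi(1)\xi(1)^*+\eta(1)^*\eta(1)$ for $(2^{j-1},2^j]$. Then $\sum2^j\tau(e_j)\le4$. Let $g\in E$ and $r\ge0$. From $f(g)=\xi(1)\eta(g)$ we get
\[
\sum_j\|e_{j-r}f(g)e_j\|_1\le\sum_j2^{(j-r)/2}\,\tau(e_j)^{1/2}\,\|\eta(g)e_j\|_2\le2^{1-r/2}.
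\]
For $r<0$, the formula $f(g)=\xi(g)\eta(1)$ gives the same bound with $|r|$ in place of $r$. Put $p_j=e_j+\dots+e_{j+l-1}$. Then
\[
\Big\|f(g)-\frac1l\sum_jp_jf(g)p_j\Big\|_1\le\frac1l\sum_{r\in\bZ}|r|\,2^{1-|r|/2}\le\frac{33}l .
\]

Give $N'=\bigoplus_jp_jNp_j$ the trace $\tau'((y_j))=l^{-1}\sum2^j\tau(y_j)$. Its mass is at most $8/l\le1$. Put
\[
u'(x)=(p_ju(x)p_j)_j,\qquad f'(g)=(2^{-j}p_jf(g)p_j)_j .
\]
For $g\in E$ we have $|\tau'(f'(g)^*u'(g))-\vf(g)|\le\delta+33/l$. Also $\|f'(g)\|_2^2\le2^l$, because $\|p_j\xi(1)\|^2\le2^{j+l}$. Finally, for $g,h\in E$, the functional $\tau'(f'(gh)^*\,\cdot)$ is the coefficient given by the vectors $(l^{-1/2}p_j\eta(h)^*)_j$ and $(l^{-1/2}p_j\xi(g))_j$. These have norm at most $1$.

\emph{Step 3: the limit.} Let $\cN$ be the tracial ultraproduct of the algebras $N'$ along a cofinal ultrafilter on the pairs $(E,\delta)$. The maps $u'$ define a complete contraction $\tilde u:M\to\cN$. By the $L^2$ bound, the functionals $\lim\tau'(f'(g)^*\,\cdot)$ are normal on $\cN$, and so define $\tilde f:U(M)\to L^2(\cN)$. This function is factorable: take the ultraproduct of the representations and vectors in Step 2, and restrict to the summand on which $\prod N'$ acts through a normal representation of $\cN$. By the choice of $l$, the mean of $\tau(\tilde f^*\tilde u)$ is nonzero.

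Proposition~\ref{normal} gives a nonzero $*$-homomorphism $\theta:M\to M_k(\cN)$, approximated by convex combinations of maps \eqref{hull} built from $\tilde u$. Lift $\theta(1)$ to projections $p'\in M_k(N')$, and lift the coefficients $a,b$ without increasing their norms. Given a finite $S\subset G$ and $\ep>0$, we obtain, for some pair $(E,\delta)$ with $\delta<\ep$, a map $w:M\to p'M_k(N')p'$ such that $\|w\|_{cb}\le C$ and
\[
\|w(1)-p'\|_2^2+\sum_{g,h\in S}\|w(g)^*w(h)-w(g^{-1}h)\|_2^2<\ep\|p'\|_2^2 .
\]
The algebra $p'M_k(N')p'$ is a direct sum of factors $N^t$ with $t<k\ep$. Both sides of the inequality are sums over these summands, so it holds in at least one of them. Now let $S$ increase to $G$ and let $\ep\to0$.
\end{proof}

\begin{prop}\label{singular}
Keep these assumptions. Let $P_1,P_2\subset M$ be copies of $L(\G)$, possibly equal, with $P_1'\cap M=\bC$. Then there are $P_a$-$N$-bimodules $\cH_a$, for $a=1,2$, of right dimension less than $1$, and a nonzero bounded $(P_1\cap P_2)$-$N$-bimodule map $\cH_2\to\cH_1$.
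\end{prop}

\begin{proof}
Let $\G_a\subset U(P_a)$ be the copies of $\G$. Apply Lemma~\ref{slice} to the group they generate, and then Theorem~\ref{stab} to each $\G_a$. We get finite representations $\pi_a$ over $N^{t_i}$ and columns $\zeta_a$, whose dependence on $i$ we suppress. Put
\[
\bar u(x)=\m_{g\in\G_1}\m_{h\in\G_2}\ \pi_1(g)^*\zeta_1\,u_i(gxh)\,\zeta_2^*\pi_2(h)^*,\qquad x\in M .
\]
This map is completely bounded, and $\bar u(gxh)=\pi_1(g)\bar u(x)\pi_2(h)$ for $g\in\G_1$ and $h\in\G_2$.

The number $\tau(\zeta_1^*\bar u(1)\zeta_2)$ is the iterated mean of a function of $(g,h)$ which tends pointwise to $1$ as $i\to\infty$. By \eqref{pair} this function is a scalar multiplier in each variable, with a uniform bound. By Corollary~\ref{Tstar} both means can be replaced by $\mu_n$, with error $O(\ep_n)$ uniformly in $i$. So this number tends to $1$. Fix $i$ such that $c=\bar u(1)\ne0$ and $t_i\Tr\pi_a(1)<1$ for $a=1,2$.

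The normal and singular parts of $\bar u$ satisfy the same equivariance as $\bar u$. We claim that the singular part $w$ vanishes at $1$. Consider
\[
\omega(x)=\m_{g\in\G_1}\Tr\big(w(1)^*\pi_1(g)^*w(xg)\big)=\m_{g\in\G_1}\Tr\big(w(1)^*w(g^*xg)\big).
\]
The integrand is a scalar multiplier of norm $O(\|x\|)$. By Corollary~\ref{Tstar}, $\omega$ is a norm limit of singular functionals, and so it is singular. It is also invariant under conjugation by $\G_1$.

But $\tau$ is the only $\G_1$-invariant state on $M$. Indeed, by Day's convexity argument, such a state is a weak* limit of normal states that are asymptotically invariant in norm. By the Powers--St{\o}rmer inequality, the square roots of their densities are almost invariant vectors in $L^2(M)$. These converge to $1$, by property (T) and $P_1'\cap M=\bC$. By the Jordan decomposition, $\omega$ is therefore a multiple of $\tau$, and hence is zero. Since $\omega(1)=\|w(1)\|_2^2$, the claim follows.

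So we may replace $\bar u$ by its normal part without changing $c$. View the $\pi_a$ as representations on right $N$-modules $\cH_a'$, of dimensions $t_i\Tr\pi_a(1)<1$. Let $\cH_1$ and $\cH_2$ be the closed spans of $\pi_1(\G_1)c\cH_2'$ and $\pi_2(\G_2)c^*\cH_1'$. The positive definite functions $\langle\pi_1(g)c\xi,c\xi\rangle=\langle\bar u(g)\xi,c\xi\rangle$ extend to normal functionals on $P_1$. So $\pi_1$ extends to a normal representation of $P_1$ on $\cH_1$, and similarly for $\pi_2$ on $\cH_2$. By normality, $\pi_1(x)c=\bar u(x)=c\pi_2(x)$ for $x\in P_1\cap P_2$.
\end{proof}

\section{Construction of the factor}\label{S4}

Put $P=L(\G)$, and let $P_1,P_2$ be two copies of it. Call a bimodule \emph{finite} if its right dimension is finite. Let $\cF$ be a maximal family of pairwise disjoint nonzero finite $P$-$P$-bimodules that contains $L^2(P)$. Let $\cF'$ be a maximal such family of $P$-$P^{\op}$-bimodules.

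Both families are countable, by Popa's separability argument \cite{Po1}. Indeed, a finite bimodule is given by a $*$-homomorphism into $M_n(P)$ or $M_n(P^{\op})$. By property (T), any homomorphism that is $\|\cdot\|_2$-close enough to a given nonzero one, on a fixed finite subset of $\G$, has a nonzero intertwiner with it.

Consider the following countable list of separable bimodules, where $a,b\in\{1,2\}$:
\begin{itemize}
\item[(i)] each $K\in\cF$ as a $P_a$-$P_b$-bimodule, except when $K=L^2(P)$ and $a=b$;
\item[(ii)] each $K\in\cF'$ as a $P_a$-$P_b^{\op}$-bimodule;
\item[(iii)] the relative tensor products $K\otimes\overline{K'}$ as $P_1$-$P_2$-bimodules, with $K,K'$ both in $\cF$ or both in $\cF'$.
\end{itemize}
The next lemma is a weak mixing version of the coarseness theorems in \cite{Po3,FIT}.

\begin{lem}\label{generic}
There are unital embeddings of the hyperfinite {\rm II}$_1$ factor $Q$ in $P_1$ and $P_2$, and unitaries $w_n\in Q$, such that
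\begin{equation}\label{mix}
\sup\{|\langle w_n\xi x,\eta\rangle|:x\in Q,\ \|x\|\le1\}\to0
\end{equation}
for all $\xi,\eta$ in any of the listed bimodules or in $L^2(P_a)\ominus L^2(Q)$.
\end{lem}

\begin{proof}
Put $A=P_1\oplus P_2$. Let $\cH$ be the direct sum of $L^2(A)$ and the listed bimodules. Then $A$ acts on both sides of $\cH$, the right action being reversed on summands of type (ii). Fix a dense sequence $(\xi_i)$ in $\cH$.

We construct unital subalgebras $Q_0=\bC$ and $Q_{n+1}=Q_n\otimes M_2$ of $A$, where the new copy of $M_2$ is generated by anticommuting symmetries $w_n,w_n'$. Let $\xi_{i,n}$ be the component of $\xi_i$ orthogonal to $L^2(Q_n)\oplus L^2(Q_n)\subset L^2(A)$. Put $\phi_{ijn}(x)=\langle w_n\xi_{i,n}x,\xi_j\rangle$. We require that
\begin{align*}
\|\phi_{ijn}|_{Q_{n+1}}\|&<2^{-n}&&(i,j\le n),\\
\|\phi_{ijm}|_{Q_{n+1}}\|&<\|\phi_{ijm}|_{Q_n}\|+2^{-n}&&(i,j\le m<n).
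\end{align*}
The weak closure $Q$ of $\bigcup Q_n$ then satisfies $\|\phi_{ijn}|_Q\|\le2^{1-n}$ for $i,j\le n$. This gives \eqref{mix}.

Suppose $Q_n$ is given, and put $B=Q_n'\cap A$. We claim that for each $\ep>0$ there is a finite partition $(p_k)$ of $1$ into projections of $B$ with $\|\sum p_k\xi_{i,n}p_k\|<\ep$ for $i\le n$. Refining a partition does not increase this norm. So we may treat one vector and one type of summand at a time.

For $L^2(P_a)$, which is a tensor product of $L^2(Q_n)$ with $L^2(Q_n'\cap P_a)$, use Popa's theorem that the ultrapower of a separable II$_1$ factor contains a Haar unitary free from that factor \cite{Po2}. Lifting a fine spectral partition of this unitary gives the claim.

For the other types it suffices, by iteration, to do the following. Given a projection $p\in B$ and $\xi=p\xi p\neq0$, we find a partition of $p$ with $\|\sum p_k\xi p_k\|^2\le\frac34\|\xi\|^2$.

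In types (i) and (iii) there are no nonzero $A$-central vectors. By summing over matrix units, the corner then has no nonzero $pBp$-central vectors. So some unitary $w\in pBp$ with finite spectrum satisfies $\|w\xi w^*-\xi\|\ge\|\xi\|$, and its spectral partition works.

In type (ii), take a unital copy of $M_2$ in $pBp$, with Pauli matrices $\sigma_1,\sigma_2,\sigma_3$. It acts by two commuting representations, and $\sum\sigma_r\otimes\sigma_r\le1$. So the average of the three projections $\xi\mapsto\frac12(\xi+\sigma_r\xi\sigma_r)$ is at most $2/3$. The spectral partition of some $\sigma_r$ therefore works. This proves the claim.

We may also make all the $p_k$ of arbitrarily small trace. Choose anticommuting symmetries $s_k,s_k'$ in $p_kBp_k$. Put $w=\sum\pm s_k$ and $w'=\sum\pm s_k'$, with independent random signs. Let $\sigma\in\{w,w',ww'\}$, $\xi=\xi_{i,n}$ and $\eta\in\cH$. In the expansion
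\[
\langle w\xi\sigma,\eta\rangle=\sum_{k,l}\langle w\,p_k\xi p_l\,\sigma,\,p_k\eta p_l\rangle
\]
the terms with $k=l$ contribute at most $\ep\|\eta\|$. The sum of the others has second moment at most $2\|\xi\|^2\max_k\|p_k\eta\|^2$. Likewise, for any vector $\xi'$, the numbers $\langle w\xi',\eta\rangle$ and $\langle\xi'\sigma,\eta\rangle$ have second moment at most $\|\xi'\|^2\max_k(\|p_k\eta\|^2+\|\eta p_k\|^2)$. So any finitely many of these quantities, prescribed in advance, can be made arbitrarily small together.

Take $w_n=w$ and $w_n'=w'$. A contraction in $Q_{n+1}$ has the form $x_0+\sum_\sigma x_\sigma\sigma$, with contractions $x_0,x_\sigma$ in the finite dimensional algebra $Q_n$. Both requirements follow.
\end{proof}

From now on
\[
M=P_1*_QP_2 .
\]
It has separable predual. It is Connes embeddable, because this property passes to free products amalgamated over a hyperfinite algebra \cite{BDJ}.

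\begin{prop}\label{rigid}
We have $Q'\cap M=\bC$, so $M$ is a {\rm II}$_1$ factor. Moreover:
\begin{itemize}
\item[(1)] If $\cH_a$ are finite $P_a$-$M$-bimodules and there is a nonzero $Q$-$M$-bimodule map $\cH_2\to\cH_1$, then $\cH_1$ has right dimension at least $1$.
\item[(2)] Every finite $M$-$M$-bimodule is a multiple of $L^2(M)$.
\item[(3)] If $\cH_a$ are finite $P_a$-$M^{\op}$-bimodules, then every $Q$-$M^{\op}$-bimodule map $\cH_2\to\cH_1$ is zero.
\end{itemize}
\end{prop}

\begin{proof}
Suppose $K$ satisfies \eqref{mix}. For right bounded $\xi,\eta\in K$, the $Q$-valued inner products $\langle\eta,w_n\xi\rangle_Q$ are bounded and tend to $0$ in $L^1$, hence strongly. So conjugation by $w_n$ tends weakly to $0$ on $K\otimes_Q\mathcal L$, for every $Q$-bimodule $\mathcal L$. Thus $K\otimes_Q\mathcal L$ has no nonzero $Q$-central vectors.

Decomposing $L^2(M)\ominus L^2(Q)$ according to the first letter of a reduced word now gives $Q'\cap M=\bC$. The decomposition into reduced words also shows that, as a $P_b$-$P_{b'}$-bimodule,
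\begin{equation}\label{words}
L^2(M)\cong\delta_{bb'}L^2(P_b)\ \oplus\ L^2(P_b)\otimes_Q\mathcal L\otimes_QL^2(P_{b'})
\end{equation}
for some $Q$-bimodule $\mathcal L$.

We use the theorem of Ioana, Peterson and Popa \cite{IPP}, in the generality of \cite[Theorem 3.3]{BHR}. It says that a property (T) subalgebra of a corner of $M_n(P_1*_QP_2)$ intertwines, in Popa's sense, into $P_1$ or into $P_2$. So a nonzero finite $P$-$M$-bimodule is not disjoint from all of the bimodules
\[
I(K,b)=K\otimes_{P_b}L^2(M),\qquad K\in\cF,\quad b=1,2 .
\]
By maximality, it is a direct sum of subbimodules of these.

Let $P_1$ act on the left of $I(K,b)$, and $P_2$ on the left of $I(K',b')$. By finiteness, a $Q$-$M$-bimodule map $I(K',b')\to I(K,b)$ is a $Q$-central vector in $K\otimes_{P_b}L^2(M)\otimes_{P_{b'}}\overline{K'}$. The first summand of \eqref{words} contributes no such vector, by \eqref{mix} for type (iii). By \eqref{mix} for type (i), the second contributes none unless $K=K'=L^2(P)$, $b=1$ and $b'=2$. In that case both bimodules are $L^2(M)$, and the map lies in $Q'\cap M=\bC$.

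Since $L^2(M)$ is an irreducible $P_a$-$M$-bimodule, we can write $\cH_a=L^2(M)^{k_a}\oplus\cH_a'$ with $\cH_a'$ disjoint from $L^2(M)$. We have shown that a $Q$-$M$-bimodule map $\cH_2\to\cH_1$ is a scalar $k_1\times k_2$ matrix between the first summands, and is zero elsewhere. This gives (1). Applying it to the identity map of a finite $M$-$M$-bimodule gives (2).

For (3), run the same argument for $M^{\op}=P_1^{\op}*_{Q^{\op}}P_2^{\op}$, with $\cF'$ and types (ii) and (iii). This time there is no exceptional case.
\end{proof}

\section{The trace on $CB(M)$ and the main theorem}\label{S5}

\begin{thm}\label{hom}
The map $T\mapsto T^\circ$ is a contractive multiplicative projection of $CB(M)$ onto $M\otimes_{eh}M$. It annihilates the singular maps, and the maps that factor completely boundedly through $M^{\op}$. The functional $\tr$ is a trace on $CB(M)$.
\end{thm}

\begin{proof}
Let $u,v\in CB(M)$. By Propositions~\ref{singular} and \ref{rigid}(1),
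\begin{equation}\label{nosing}
\tr(v_su)=0 .
\end{equation}
Taking $u=L_{a,b}$ gives $(v_s)^\circ=0$.

Suppose that $\tr(v_nu)\ne0$. By Proposition~\ref{normal}, $u$ correlates with a homomorphism $M\to M_k(M)$. By Proposition~\ref{rigid}(2) this homomorphism is conjugate to $x\mapsto x\otimes1$. So $\tr(L_{a,b}u)\ne0$ for some $a,b$; that is, $u^\circ\ne0$. Applying this to $u-u^\circ$, we see that $\tr(v_nu)=\tr(v_nu^\circ)$ for all $u$.

Write $u^\circ=\sum L_{a_j,b_j}$. By \eqref{trace}, \eqref{sum} and \eqref{nosing},
\[
\tr(vu)=\tr(v_nu^\circ)=\sum_j\tr(vL_{a_j,b_j})=\sum_j\tr(v^\circ L_{a_j,b_j})=\tr(v^\circ u^\circ).
\]
Replacing $v$ by $L_{a,b}v$ gives $(vu)^\circ=v^\circ u^\circ$. If $v^\circ=\sum L_{c_k,d_k}$, then $\tr(vu)=\sum_{j,k}\tau(c_ka_j)\tau(b_jd_k)$. This sum converges absolutely and is symmetric in $u$ and $v$. So $\tr$ is a trace.

Finally let $u:M\to M^{\op}$ and $v:M^{\op}\to M$. If $\tr(vu)\ne0$, then Proposition~\ref{normal} or Proposition~\ref{singular} contradicts Proposition~\ref{rigid}(3). The same applies to $L_{a,b}v$, so $(vu)^\circ=0$.
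\end{proof}

Let $X_n$ be the direct sum of $n$ copies of $M$ followed by $n$ copies of $M^{\op}$. For $T=[T_{ij}]\in CB(X_n)$ put $\tr(T)=\sum_{i\le n}\tr(T_{ii})$. This is a trace, by Theorem~\ref{hom}.

\begin{defn}
Let $\mathcal C$ be the class of operator spaces $Y$ that are completely isomorphic to the range of an idempotent $E\in CB(X_n)$, for some $n$. Put $d(Y)=\tr(E)$.
\end{defn}

\begin{lem}\label{dim}
The number $d(Y)$ depends only on the complete isomorphism class of $Y$. It is additive on direct sums, and nonnegative. For projections $p,q\in M_k(M)$, the space $pM_k(M)q$ has $d=\Tr(p)\Tr(q)$, and its conjugate has $d=0$.
\end{lem}

\begin{proof}
After enlarging $n$, idempotents with completely isomorphic ranges have the form $ST$ and $TS$. So $d$ is well defined, and additivity is clear.

Send $\sum L_{a_j,b_j}$ to the absolutely convergent sum $\sum a_j\otimes b_j\in L^2(M\bar\otimes M^{\op})$. This respects products and traces. By Theorem~\ref{hom}, it takes $[E_{ij}^\circ]_{i,j\le n}$ to an idempotent $z\in L^2(M_n(M\bar\otimes M^{\op}))$ with $\Tr z=\tr(E)$. If $r$ is the range projection of $z$, then $rz=z$ and $zr=r$. So $\Tr z=\Tr r\ge0$.

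The space $pM_k(M)q$ is the range of the idempotent $x\mapsto pxq$ on a sum of $k^2$ copies of $M$. Its diagonal entries are $L_{p_{ii},q_{jj}}$, so \eqref{trace} gives the value of $d$. The conjugate space is complemented in a sum of copies of $\overline M\cong M^{\op}$.
\end{proof}

\begin{thm}\label{class}
If a factor $N$ belongs to $\mathcal C$ and $d(N)>0$, then $N$ is $*$-isomorphic to $M^t$, where $t^2=d(N)$.
\end{thm}

\begin{proof}
Choose completely bounded maps $u:X_n\to N$ and $v:N\to X_n$ with $uv=\mathrm{id}_N$. The map $y\mapsto vL_{y,1}u$ is a bounded homomorphism from $N$ to $CB(X_n)$. So $y\mapsto\tr(vL_{y,1}u)$ is a bounded trace on $N$, with value $d(N)$ at $1$. Hence $N$ is finite, and this trace is $d(N)\tau$.

Let $u_i:M\to N$ and $v_i:N\to M$, for $i\le n$, be the components of $u$ and $v$. By \eqref{vfact} there are projections $e_k\in N$ with $\tau(e_k)\to0$ and $(v_i)_sL_{e_k,1}=(v_i)_s$ for all $i$. Also by \eqref{vfact}, $\tr((v_i)_nL_{e_k,1}u_i)\to0$. Therefore
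\[
\sum_i\tr((v_i)_su_i)=\lim_k\tr(vL_{e_k,1}u)=\lim_kd(N)\tau(e_k)=0 .
\]
So $\tr((v_i)_nu_i)\ne0$ for some $i$. Proposition~\ref{normal} now gives a unital inclusion $M\subset B$, where $B=N^s$ for some $s>0$. Note that $B\in\mathcal C$.

We show that this inclusion has finite index. Let $E_M:B\to M$ be the trace preserving expectation, and let $y$ be a row of length $k$ over $B$. Put
\[
h=E_M(y^*y)\in M_k(M),\qquad p=1_{[\ep,\infty)}(h),\qquad z=y\,h^{-1/2}p .
\]
The maps $x\mapsto zx$ and $b\mapsto E_M(z^*b)$ exhibit $pM_{k,1}(M)$ as a completely complemented subspace of $B$. So $\Tr p\le d(B)$, by Lemma~\ref{dim}. Letting $\ep\to0$, we see that the right $M$-submodule of $L^2(B)$ generated by the entries of $y$ has dimension at most $d(B)$. Since $y$ was arbitrary, $L^2(B)$ is a finite $M$-$M$-bimodule.

By Proposition~\ref{rigid}(2), $L^2(B)$ is generated by finitely many $M$-central vectors. Thus $B=M\otimes(M'\cap B)$, where $M'\cap B$ is a matrix algebra. So $N\cong M^t$ for some $t$, and $t^2=d(N)$ by Lemma~\ref{dim}.
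\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We have $d(M^t)=t^2$, $d(M^t\oplus M^t)=2t^2$ and $d((M^t)^{\op})=0$. This proves (2) and (3). The first half of (1) follows from Theorem~\ref{class}.

If $Y$ is a complex operator space, then the complexification of its underlying real space is completely isomorphic to $Y\oplus\overline Y$. So a real complete isomorphism between a factor $N$ and $M^t$ gives a complete isomorphism $N\oplus N^{\op}\cong M^t\oplus(M^t)^{\op}$. Hence $N$ and $N^{\op}$ belong to $\mathcal C$, and $d(N)+d(N^{\op})=t^2$. By symmetry assume that $d(N)>0$. Then $N\cong M^s$ for some $s$, by Theorem~\ref{class}. So $d(N^{\op})=0$ and $s=t$.
\end{proof}

\section{Examples}\label{S6}

\subsection{Complex structures}
For a projection $p\in M$ put $Y_p=pM\oplus\overline{(1-p)M}$. As a real operator space, $Y_p$ is completely isomorphic to $M$. We have $d(Y_p)=\tau(p)$ and $d(\overline{Y_p})=1-\tau(p)$. So the real space $M$ carries a continuum of complex structures that are pairwise not completely isomorphic. The space $Y_p$ is completely isomorphic to a complexification exactly when $\tau(p)=1/2$, and then $Y_p\cong(pM)_c$.

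\subsection{$G$-ifications}
Let $\bZ_2$ act on $M$ by sign, and let $G$ be a finite group of order $2m$ with $\bZ_2$ as a central subgroup. By its matrix form \cite[Section 5.1]{BK}, the $G$-ification $M_G$ is completely isomorphic to a sum of $m$ copies of $M$. So $d(M_G)=m$, and the complete isomorphism class of $M_G$ determines the order of $G$. By contrast, $X_G$ is completely isomorphic to $X$ when $X$ is $B(\ell^2)$ or a free group factor.

\subsection{The group factor}
Let $N$ be any II$_1$ factor. Then $L(\G)$ is completely isomorphic to a completely complemented subspace of a finite sum of copies of $N$ if and only if $L(\G)$ embeds in an amplification of $N$. For the forward direction, write the identity of $L(\G)$ as $\sum v_iu_i$. Some $\tr(v_iu_i)$ is nonzero, and we apply Proposition~\ref{normal} or Proposition~\ref{singular}, with $L(\G)$ in the role of $M$, $P_1$ and $P_2$. The converse follows by taking a conditional expectation. In particular, by \cite{CJ}, $L(\G)$ is not completely isomorphic to a free group factor.

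\subsection{Limits of the result}
The word `factor' cannot be dropped from Theorem~\ref{main}(1). Indeed $\ell^\infty$ is completely complemented in $M$, so $M$ is completely isomorphic to $M\oplus\bC$. Our proof uses complete boundedness throughout, and it does not decide whether $M$ is determined, up to opposites, by its Banach space alone.

\end{document}
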